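\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\def\proof{\noindent\textbf{Proof.}~~}
\def\qed{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{\bf\Large Stable rotating stars in the mass supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} {\small
For an adiabatic exponent $1<\gamma<4/3$ and a prescribed distribution of angular momentum, we study the equation of rotating gaseous stars with a mass constraint:
\[
\frac{\gamma}{\gamma-1}\rho^{\gamma-1}=\big(\Phi_\rho-\kappa h_\rho-\mu\big)_+\quad\text{in}~\R^3,\qquad \int_{\R^3}\rho\,dx=1,
\]
where $\Phi_\rho$ is the Newtonian potential, $\kappa h_\rho$ is the centrifugal potential and $\mu$ is a Lagrange multiplier. In this range a gas at rest has no stable equilibrium, and the variational theory of Auchmuty and Beals does not apply. We show that for every such $\gamma$ ground states exist when $\kappa>0$ is below a threshold, and that they form a set which is nonlinearly stable under axisymmetric perturbations, in the usual conditional sense. There is no solution for large $\kappa$. For a natural class of distributions we also find a second solution when $\gamma\geq6/5$, and solutions with a prescribed ratio of kinetic to gravitational energy in an optimal interval. Two open problems close the paper.
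}

\section{Introduction}\label{sect:introduction}

This paper deals with the steady rotation of a self-gravitating gas whose mass and distribution of angular momentum are given:
\begin{equation*}\tag{$P_\kappa$}\label{P}
\left\{
\begin{aligned}
&\frac{\gamma}{\gamma-1}\rho^{\gamma-1}=\big(\Phi_\rho-\kappa h_\rho-\mu\big)_+\quad\text{in}~\R^3,\\
&\int_{\R^3}\rho\,dx=1,\\
&\rho\in C_c(\R^3)~\text{is nonnegative and axisymmetric}.
\end{aligned}
\right.
\end{equation*}
Here $\gamma>1$ and $\kappa>0$ are constants and $\mu\in\R$ is an unknown. We write $x=(x_1,x_2,z)$, $r=r(x)=(x_1^2+x_2^2)^{1/2}$ and
\[
\Phi_\rho:=\frac1{|x|}*\rho,\qquad m_\rho(s):=\int_{\{r<s\}}\rho\,dx,\qquad h_\rho(r):=\int_r^\infty\frac{L(m_\rho(s))}{s^3}\,ds,
\]
where $L:[0,1]\to[0,\infty)$ is a given function.

Problem \eqref{P} comes from the Euler--Poisson system
\begin{equation}\label{eq:EP}
\partial_t\rho+\mathrm{div}(\rho v)=0,\qquad \partial_t(\rho v)+\mathrm{div}(\rho v\otimes v)+\nabla\rho^\gamma=\rho\nabla\Phi_\rho .
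\end{equation}
A solution $\rho$ of \eqref{P} and the velocity $v_\rho:=\sqrt{\kappa L(m_\rho(r))}\,r^{-2}(-x_2,x_1,0)$ form a steady state of \eqref{eq:EP}, called a rotating star. Smooth axisymmetric flows transport the specific angular momentum $j:=x_1v_2-x_2v_1$. Its distribution with respect to $\rho\,dx$ is therefore conserved, and this is the reason for prescribing $\kappa L$.

The energy associated with \eqref{P} is $E_\kappa:=U+\kappa T-W$, where
\[
U(\rho):=\frac1{\gamma-1}\int_{\R^3}\rho^\gamma dx,\qquad T(\rho):=\frac12\int_{\R^3}\frac{L(m_\rho(r))}{r^2}\rho\,dx,\qquad W(\rho):=\frac12\int_{\R^3}\rho\,\Phi_\rho\,dx .
\]
We consider it on the sets
\[
B:=\Big\{\rho\in L^1\cap L^\gamma(\R^3)~\Big|~\rho\geq0~\text{is axisymmetric},~\|\rho\|_1\leq1,~T(\rho)<\infty\Big\}
\]
and $S:=\{\rho\in B~|~\|\rho\|_1=1\}$. Along the mass preserving dilations $(s\star\rho)(x):=e^{3s}\rho(e^sx)$ one has
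\begin{equation}\label{eq:fiber}
E_\kappa(s\star\rho)=e^{as}U(\rho)+\kappa e^{2s}T(\rho)-e^{s}W(\rho),\qquad a:=3(\gamma-1).
\end{equation}
When $\gamma>4/3$ the internal energy $U$ controls $W$, and the problem is mass subcritical. When $\gamma<4/3$ the functional $U-W$ is unbounded from below on $S$. We call this case mass supercritical.

The variational theory of \eqref{P} began with Auchmuty and Beals \cite{AB71}, who minimized $E_\kappa$ on $S$ for $\gamma>4/3$. White dwarfs, whose pressure has the borderline growth $\rho^{4/3}$, were treated by Friedman and Turkington \cite{FT81}. For $\gamma>4/3$, the conditional nonlinear stability of minimizers is due to Rein \cite{Re03} without rotation and to Luo and Smoller \cite{LS09} with rotation. We refer to \cite{CF80,CY26,Li91} for further developments.

Much less is known when $\gamma<4/3$. Compactly supported stars at rest exist only for $\gamma>6/5$ and are unstable \cite{Ja14}, and the gas may collapse \cite{GHJ21}. Slowly rotating perturbations of these stars were built in \cite{JM17,SW17}. Strauss and Wu \cite{SW19} extended them to a global continuum along which the density or the support becomes unbounded. Recently, Charles \cite{Ch26} used the virial functional to study existence and instability in the mass supercritical case, for general Riesz kernels. For the Newtonian kernel all these constructions need $\gamma>6/5$, and to our knowledge none of them gives a stable star below $4/3$.

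On the other hand, astrophysicists have expected since Ledoux \cite{Le45} that rotation can stabilize a star with $\gamma<4/3$ against axisymmetric perturbations, see also \cite{To84}. The best rigorous result that we know in this direction is due to Wang \cite{Wa26}. Following the linear theory of \cite{LW23}, he showed that slow uniform rotation has this effect when $\gamma$ lies in some left neighborhood of $4/3$. The following problem has thus remained open.

\smallskip
\emph{Given $\gamma\in(1,4/3)$, does the variational problem of Auchmuty and Beals have solutions, and are there nonlinearly stable rotating stars?}
\smallskip

We shall answer both questions positively for every such $\gamma$. From now on $1<\gamma<4/3$, that is, $0<a<1$. We set $\Lambda(m):=\int_0^mL(\tau)d\tau$ and use the conditions below.
\begin{itemize}
\item[$(L0)$] $L$ is continuous and nondecreasing, and $L(0)=0$.
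\item[$(L1)$] There exists $c_0>0$ such that $L(m)\geq c_0m^2$ for all $m\in[0,1]$.
\item[$(L2)$] $mL(m)\leq3\Lambda(m)$ for all $m\in[0,1]$.
\end{itemize}
The monotonicity in $(L0)$ is Rayleigh's stability criterion. Condition $(L1)$ holds for the distribution of any bounded body of bounded density in rigid rotation. Condition $(L2)$ is needed only in some statements, to ensure that the multiplier is positive. All three hold for $L(m)=m^q$ with $0<q\leq2$. More generally, $(L1)$ and $(L2)$ hold when $L(m)/m^2$ is positive and nonincreasing. We assume $(L0)$ and $(L1)$ throughout the paper.

A ground state is a solution of \eqref{P} which has the least energy among all solutions. Our first result reads as follows.

\begin{theorem}\label{theorem:groundstate}
Let $1<\gamma<4/3$ and let $L$ satisfy $(L0)$ and $(L1)$. There exist $\kappa_0,\kappa_1\in(0,\infty)$ with the following properties.
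\begin{itemize}
\item[$(i)$] The infimum of $E_\kappa$ on $S$ is finite for every $\kappa>0$. It is negative if $\kappa<\kappa_0$. It is zero and not attained if $\kappa>\kappa_0$.
\item[$(ii)$] If $0<\kappa<\kappa_1$, then \eqref{P} has a ground state. If also $\kappa\leq\kappa_0$, the ground states are exactly the minimizers of $E_\kappa$ on $S$.
\item[$(iii)$] If $(L2)$ holds, then $\kappa_1>\kappa_0$. In particular, $E_\kappa$ has a minimizer on $S$ if and only if $0<\kappa\leq\kappa_0$.
\item[$(iv)$] If $\kappa>\kappa_2:=\frac12a^{-1/(1-a)}\kappa_0$, then \eqref{P} has no solution.
\end{itemize}
\end{theorem}

\begin{remark}
Taking the mass equal to one is no restriction. If $\rho$ solves \eqref{P} and $t:=M^{-(2-\gamma)/(4-3\gamma)}$, then $Mt^3\rho(t\,\cdot)$ is a rotating star of mass $M$ with $j^2=\kappa M^{(6-4\gamma)/(4-3\gamma)}L(m/M)$. Hence, for the law $j^2=L(m/M)$, ground states exist for all large masses and there is no solution for small masses.
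\end{remark}

We turn to the dynamics. Let $H(\rho,v):=\frac12\int_{\R^3}\rho|v|^2dx+U(\rho)-W(\rho)$. A weak solution $(\rho,v)$ of \eqref{eq:EP} on $[0,t^*)$, with $t^*\leq\infty$, is called admissible if
\begin{itemize}
\item[$(A1)$] $\rho\in C([0,t^*),L^1(\R^3))$, and at each time $\rho\geq0$ is axisymmetric and the three terms of $H$ are finite;
\item[$(A2)$] $H(\rho(t),v(t))\leq H(\rho(0),v(0))$ for all $t$;
\item[$(A3)$] $\int_{\R^3}\rho\,\varphi(j)dx$ does not depend on $t$, for any bounded $\varphi\in C(\R)$.
\end{itemize}
Classical axisymmetric solutions with compactly supported density have these properties. The counterpart of $(L1)$ for the initial data is that, for some $b>0$,
\begin{equation}\label{eq:b}
\int_{\{|j(0)|\leq s\}}\rho(0)\,dx\leq\frac sb\qquad\text{for all}~s>0 .
\end{equation}
The solutions of \eqref{P} satisfy \eqref{eq:b} with $b=\sqrt{\kappa c_0}$. So does, for a suitable $b$, any bounded and compactly supported density whose angular velocity is bounded away from zero. We denote by $\mathcal G_\kappa$ the set of ground states, which is invariant under translations in $z$, and we put
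\[
d(\rho,v):=\inf_{\bar\rho\in\mathcal G_\kappa}\Big(\|\rho-\bar\rho\|_1+\|\rho-\bar\rho\|_\gamma+\big\|\sqrt\rho\,v-\sqrt{\bar\rho}\,v_{\bar\rho}\big\|_2\Big).
\]

\begin{theorem}\label{theorem:stability}
Under the assumptions of Theorem \ref{theorem:groundstate}, let $0<\kappa<\kappa_1$. For any $b>0$ and $\varepsilon>0$ there exists $\delta>0$ such that every admissible solution with \eqref{eq:b} and $d(\rho(0),v(0))<\delta$ satisfies
\[
d(\rho(t),v(t))<\varepsilon\qquad\text{for all}~t\in[0,t^*).
\]
\end{theorem}

\begin{remark}\label{remark:stability}
\begin{itemize}
\item[$(i)$] As in \cite{LS09,Re03}, the result is conditional. It applies as long as an admissible solution exists, and we do not prove global existence. The perturbation may change both the mass and the distribution of angular momentum.
\item[$(ii)$] The proof also shows that $U$, $W$ and the kinetic energy stay bounded along any admissible solution satisfying \eqref{eq:b}, with no smallness assumption. Thus an arbitrarily slow initial rotation prevents a positive amount of mass from collapsing to a point.
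\end{itemize}
\end{remark}

Let us describe the method. It is adapted from the work of Jeanjean and Lu \cite{JL20} on normalized solutions of mass supercritical Schr\"odinger equations. We take from there two ideas. The first is to locate the ground state level on the Pohozaev manifold and to study it through a dilation invariant functional, so that the manifold need not be smooth. In our case
\begin{equation}\label{eq:level}
e_\kappa:=\inf_{\mathcal P_\kappa}E_\kappa,\qquad \mathcal P_\kappa:=\big\{\rho\in B\setminus\{0\}~\big|~aU(\rho)+2\kappa T(\rho)=W(\rho)\big\},
\end{equation}
and the constraint is the virial theorem. The second idea is that the level is monotone in the mass, so a loss of mass at infinity is excluded once the multiplier of the weak limit is positive. This sign is then read from the Nehari and Pohozaev identities. As in \cite{BM21}, we build the monotonicity into the problem by working on $B$ instead of $S$. The sign of $\mu$ is a real issue here: when $\mu=0$ the star has an envelope of size $|x|^{-1/(\gamma-1)}$, whose mass is finite precisely when $\gamma<4/3$.

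The new ingredient which makes the scheme work is the family of inequalities
\begin{equation}\label{eq:key}
W(\rho)\leq C\,U(\rho)^{(1-2\beta)/a}\,T(\rho)^\beta\qquad\text{for}~\rho\in B~\text{and}~\beta_0<\beta<\tfrac12,
\end{equation}
where
\[
\beta_0:=\frac{6-5\gamma}{9-7\gamma}\quad\text{if}~\gamma<\frac65,\qquad\qquad\beta_0:=0\quad\text{if}~\gamma\geq\frac65 .
\]
Rotation keeps the gas away from the axis. Away from the axis an axisymmetric density can concentrate only on circles, where the potential is logarithmic, and any $\gamma>1$ is enough to resist it.

The exponent $\beta$ has a physical meaning. The standard measure of how fast a star rotates is the ratio
\[
\beta_\kappa(\rho):=\kappa T(\rho)/W(\rho),
\]
which the virial theorem confines to $(0,1/2)$. The extremals of \eqref{eq:key} are stars for which this ratio equals $\beta$.

\begin{theorem}\label{theorem:ratio}
Let $1<\gamma<4/3$ and let $L$ satisfy $(L0)-(L2)$. For any $\beta\in(\beta_0,1/2)$ there exist $\kappa>0$ and a solution $\rho$ of \eqref{P} with $\beta_\kappa(\rho)=\beta$. If $\gamma\geq6/5$ or $L(m)=m^2$, no solution has a ratio outside this interval.
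\end{theorem}

Our last result shows that the mass and the angular momentum do not determine the equilibrium.

\begin{theorem}\label{theorem:second}
Let $6/5\leq\gamma<4/3$ and let $L$ satisfy $(L0)-(L2)$. For any $0<\kappa\leq\kappa_0$, problem \eqref{P} has a solution of positive energy, which is therefore not a ground state.
\end{theorem}

\begin{remark}
The map \eqref{eq:fiber} has the same shape as for the cubic-quintic Schr\"odinger equation. For that equation, a one-parameter family of quotients of Weinstein type \cite{We83} was used in \cite{KOPV17}, and local minimizers of positive energy were found in \cite{JL22}. Theorem \ref{theorem:ratio} and the range $\kappa_0<\kappa<\kappa_1$ are modeled on these two works.
\end{remark}

The plan of the paper is the following. Section \ref{sect:preliminaries} contains the proof of \eqref{eq:key} and some related facts. Section \ref{sect:multiplier} studies the critical points of $E_\kappa$ on $B$ and the sign of their multipliers. Theorems \ref{theorem:groundstate} and \ref{theorem:stability} are proved in Sections \ref{sect:groundstate} and \ref{sect:stability}, and Theorems \ref{theorem:ratio} and \ref{theorem:second} in Section \ref{sect:further}. Section \ref{sect:final} discusses $(L1)$ and states two open problems.

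\section{Preliminary results}\label{sect:preliminaries}

By Tonelli's theorem,
\begin{equation}\label{eq:T}
T(\rho)=\int_0^\infty\frac{\Lambda(m_\rho(s))}{s^3}ds,\qquad \int_{\R^3}\rho\,h_\rho\,dx=\int_0^\infty\frac{m_\rho(s)L(m_\rho(s))}{s^3}ds .
\end{equation}
Since $\Lambda$ is convex, so are the functional $T$ and the set $B$. From $(L1)$ and the monotonicity of $m_\rho$ we get
\begin{equation}\label{eq:Theta}
\Theta(\rho):=\sup_{s>0}\frac{m_\rho(s)^3}{s^2}\leq\frac6{c_0}T(\rho).
\end{equation}
We define $X\supset B$ in the same way as $B$, with the condition $\Theta(\rho)<\infty$ in place of $T(\rho)<\infty$. Recall that $W^{1/2}$ is a Hilbert norm on $\dot H^{-1}(\R^3)$.

We write $\rho^*$ for the Steiner symmetrization of $\rho$ in the variable $z$. It leaves $m_\rho$, $U$, $T$ and $\Theta$ unchanged. The one-dimensional Riesz inequality \cite[Chapter 3]{LL01}, applied on each pair of vertical lines, gives
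\begin{equation}\label{eq:Riesz}
\iint f(x)g(y)k(|x-y|)dxdy\leq\iint f^*(x)g^*(y)k(|x-y|)dxdy
\end{equation}
for $f,g\geq0$ and any nonincreasing $k\geq0$. In particular $W(\rho)\leq W(\rho^*)$.

\begin{lemma}\label{lemma:shell}
Let $f\geq0$ be axisymmetric, vanish outside $\{R\leq r<2R\}$ and have mass $m$. With $C$ depending only on $\gamma$ and $\alpha$, one has
\begin{itemize}
\item[$(i)$] $\|\Phi_f\|_\infty\leq CR^{a\alpha-1}m^{1-\gamma\alpha}U(f)^\alpha$ if $0<\alpha\leq1/\gamma$;
\item[$(ii)$] $W(f)\leq CR^{a\alpha-1}m^{2-\gamma\alpha}U(f)^\alpha$ if $0<\alpha\leq2/\gamma$.
\end{itemize}
\end{lemma}
\proof Replacing $f$ by $R^3f(R\,\cdot)$, we may take $R=1$. For two points whose angles differ by $\phi$,
\[
|x-x'|^2=(r-r')^2+(z-z')^2+4rr'\sin^2(\phi/2).
\]
If $1\leq r'<2$ and $|\phi|\leq\pi$, this is at least $(z-z')^2+c\phi^2$, as one sees by considering $r\geq1/2$ and $r<1/2$ separately. Hence
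\begin{equation}\label{eq:log}
\int_{-\pi}^\pi\frac{d\phi}{|x-x'|}\leq C\ell(z-z'),\qquad \ell(t):=\ln\Big(1+\frac1{|t|}\Big).
\end{equation}
So $\Phi_f(x)\leq C(\ell*g)(z)$ with $g(z):=\int f\,dx_1dx_2$. Note that $\ell\in L^q(\R)$ for all $1<q<\infty$ and that $\|g\|_{L^p(\R)}\leq C\|f\|_p$. The inequalities of H\"older and Young now give
\[
\|\Phi_f\|_\infty\leq C\|f\|_p,\qquad W(f)\leq C\|f\|_p^2\qquad\text{for}~1<p\leq\gamma .
\]
Finally $\|f\|_p\leq m^{1-\tau}\|f\|_\gamma^\tau$, where $\tau$ runs over $(0,1]$ as $p$ runs over $(1,\gamma]$. We choose $\tau=\gamma\alpha$ for $(i)$ and $\tau=\gamma\alpha/2$ for $(ii)$. \qed

To each $\beta\in(0,1/2)$ we associate the numbers
\begin{equation}\label{eq:exponents}
\alpha=\alpha(\beta):=\frac{1-2\beta}a,\qquad \theta=\theta(\beta):=2-\gamma\alpha-3\beta=\frac{5\gamma-6+(9-7\gamma)\beta}{a}.
\end{equation}
The function $\theta$ is affine and equals $1/2$ at $\beta=1/2$. Thus $\theta(\beta)>0$ if and only if $\beta>\beta_0$. We also note that
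\begin{equation}\label{eq:betastar}
\alpha+\beta-1=\frac{2-a}{a}(\beta_*-\beta),\qquad\text{where}~\beta_*:=\frac{1-a}{2-a}.
\end{equation}
Since $\theta(\beta_*)=2(\gamma-1)/(2-a)>0$, we have $\beta_0<\beta_*<1/2$. Lastly, let
\[
Q_\rho(R):=\sup_{z_0\in\R}\int_{\{r<R,\,|z-z_0|<R\}}\rho\,dx .
\]

\begin{lemma}\label{lemma:key}
Let $\beta_0<\beta<1/2$. For $\rho\in X$ and $R>0$, writing $U=U(\rho)$ and $\Theta=\Theta(\rho)$, the following estimates hold with $C=C(\gamma,\beta)$.
\begin{itemize}
\item[$(i)$] $W(\rho\one_{\{r\geq R\}})\leq CU^\alpha R^{-2\beta}$ and $W(\rho\one_{\{r<R\}})\leq CU^\alpha\Theta^\beta(R^2\Theta)^{\theta/3}$.
\item[$(ii)$] $W(\rho)\leq CU^\alpha\Theta^\beta$. In particular, \eqref{eq:key} holds.
\item[$(iii)$] If $\gamma\alpha\leq1/4$, then $W(\rho)\leq C\big(Q_\rho(R)^{1/4}U^\alpha\Theta^\beta+U^\alpha R^{-2\beta}+R^{-1}\big)$.
\end{itemize}
\end{lemma}
\proof For $k\in\mathbb Z$, let $R_k:=2^kR$, let $\rho_k:=\rho\one_{\{R_k\leq r<2R_k\}}$ and let $m_k$ be the mass of $\rho_k$. We have $2-\gamma\alpha=3\beta+\theta>0$. By Lemma \ref{lemma:shell} $(ii)$ and the definition of $\Theta$,
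\begin{equation}\label{eq:dyadic}
W(\rho_k)\leq CU^\alpha R_k^{-2\beta}m_k^{3\beta+\theta},\qquad m_k\leq\min\big\{1,(4R_k^2\Theta)^{1/3}\big\}.
\end{equation}

$(i)$ We use the triangle inequality for $W^{1/2}$ and sum two geometric series. For $k\geq0$ we take the first bound on $m_k$, and for $k<0$ the second.

$(ii)$ Choose $R=\Theta^{-1/2}$ in $(i)$, and recall \eqref{eq:Theta}.

$(iii)$ Now $\theta>1/4$ and $3\beta+\theta-1/4\geq1$. For $k<0$, cut $\rho_k$ into the pieces $\rho_{kl}:=\rho_k\one_{\{lR\leq z<(l+1)R\}}$, $l\in\mathbb Z$. Each piece has mass at most $Q_\rho(R)$, and pieces which are not adjacent lie at distance at least $R$. By the Cauchy--Schwarz inequality for adjacent pieces and Lemma \ref{lemma:shell} $(ii)$,
\[
W(\rho_k)\leq\frac{m_k^2}{2R}+3\sum_lW(\rho_{kl})\leq\frac{m_k^2}{2R}+CQ_\rho(R)^{1/4}U^\alpha R_k^{-2\beta}m_k^{3\beta+\theta-1/4}.
\]
The bound on $m_k$ in \eqref{eq:dyadic} gives $\sum_k\big(R_k^{-2\beta}m_k^{3\beta+\theta-1/4}\big)^{1/2}\leq C\Theta^{\beta/2}$. Since $\sum_km_k\leq1$, we obtain
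\[
W(\rho\one_{\{r<R\}})\leq C\big(R^{-1}+Q_\rho(R)^{1/4}U^\alpha\Theta^\beta\big).
\]
The region $\{r\geq R\}$ is covered by $(i)$. \qed

\begin{lemma}\label{lemma:weak}
Let $\{\rho_n\}\subset X$ be such that $U(\rho_n)$ and $\Theta(\rho_n)$ are bounded and $\rho_n\rightharpoonup\rho$ in $L^\gamma(\R^3)$.
\begin{itemize}
\item[$(i)$] One has $\rho\in X$ and $m_\rho(s)\leq\liminf m_{\rho_n}(s)$ for all $s>0$. Moreover $U(\rho)\leq\liminf U(\rho_n)$ and $T(\rho)\leq\liminf T(\rho_n)$.
\item[$(ii)$] If $\rho_n=\rho_n^*$ for all $n$, or if $\{\rho_n\}$ is tight, then $W(\rho_n-\rho)\to0$.
\end{itemize}
\end{lemma}
\proof Item $(i)$ follows from weak lower semicontinuity, \eqref{eq:T} and Fatou's lemma.

For $(ii)$, let $D_Z:=\{1/Z\leq r\leq Z,~|z|\leq Z\}$ and $f_n:=\rho_n\one_{\{|z|>Z\}}$. For fixed $R$, we have $\sup_nQ_{f_n}(R)\to0$ as $Z\to\infty$. This is clear for a tight sequence. If $\rho_n=\rho_n^*$, it follows from $\int\rho_n\,dx_1dx_2\leq1/(2|z|)$. Apply Lemma \ref{lemma:key} $(iii)$ to $f_n$, taking first $R$ and then $Z$ large, and apply Lemma \ref{lemma:key} $(i)$ to $\rho_n$. We find
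\[
\sup_nW\big(\rho_n\one_{\R^3\setminus D_Z}\big)\to0\qquad\text{as}~Z\to\infty,
\]
and the same holds for $\rho$. As in \eqref{eq:log}, on axisymmetric functions in $L^\gamma(D_Z)$ the map $f\mapsto\Phi_f|_{D_Z}$ has a kernel bounded by $C_Z\ell(z-z')$. This kernel belongs to $L^{\gamma'}(D_Z\times D_Z)$, where $\gamma':=\gamma/(\gamma-1)$, so the map is compact into $L^{\gamma'}(D_Z)$. Hence $W((\rho_n-\rho)\one_{D_Z})\to0$ for each $Z$, and the claim follows. \qed

\begin{lemma}\label{lemma:extremal}
For $\beta_0<\beta<1/2$, the dilation invariant quotient $W/(U^\alpha T^\beta)$ attains its supremum $K_\beta\in(0,\infty)$ on $B\setminus\{0\}$. A maximizer can be chosen with $U=\alpha W$.
\end{lemma}
\proof After symmetrization and dilation, a maximizing sequence satisfies $\rho_n=\rho_n^*$ and $T(\rho_n)=1$. Pick $\beta_0<\beta_-<\beta<\beta_+<1/2$. By \eqref{eq:key},
\[
cU(\rho_n)^\alpha\leq W(\rho_n)\leq C\min\big\{U(\rho_n)^{\alpha(\beta_-)},U(\rho_n)^{\alpha(\beta_+)}\big\}.
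\]
So $U(\rho_n)$ and $W(\rho_n)$ stay between two positive constants. By Lemma \ref{lemma:weak}, a weak limit of $\{\rho_n\}$ is nonzero and is a maximizer. Since $a\neq1$, one of its dilations satisfies $U=\alpha W$. \qed

\section{The sign of the Lagrange multiplier}\label{sect:multiplier}

Our variational arguments will produce elements of $B$ with the property below. In this section we find out when they solve \eqref{P}.

\begin{definition}
We say that $\rho\in B$ is a critical point of $E_\kappa$ if
\begin{equation}\label{eq:critical}
(U+\kappa T)(\tilde\rho)-(U+\kappa T)(\rho)\geq\int_{\R^3}\Phi_\rho(\tilde\rho-\rho)dx\qquad\text{for all}~\tilde\rho\in B .
\end{equation}
\end{definition}

\begin{lemma}\label{lemma:EL}
Let $\rho\neq0$ be a critical point of $E_\kappa$. Then $\rho$ is bounded and continuous, and for some $\mu\geq0$
\begin{equation}\label{eq:EL}
\gamma'\rho^{\gamma-1}=\big(\Phi_\rho-\kappa h_\rho-\mu\big)_+\qquad\text{in}~\R^3 .
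\end{equation}
If $\mu>0$, then $\rho$ solves \eqref{P}.
\end{lemma}
\proof Let $G:=\gamma'\rho^{\gamma-1}+\kappa h_\rho-\Phi_\rho$. Let $\varphi$ be bounded and axisymmetric, with compact support in $\{r>0\}$, and such that $\rho+t\varphi\in B$ for small $t>0$. Then \eqref{eq:critical} and \eqref{eq:T} give $\int G\varphi\,dx\geq0$. Taking $\varphi$ with zero mean, we see that $G$ equals a constant $-\mu$ a.e. on $\{\rho>0\}$ and that $G\geq-\mu$ a.e. elsewhere. So \eqref{eq:EL} holds a.e. Taking $\varphi\leq0$ gives $\mu\geq0$. If $\|\rho\|_1<1$ we may also take $\varphi\geq0$, and then $\mu=0$.

\smallskip
\textbf{Claim.} \emph{For any $\varepsilon>0$ one has $\Phi_\rho\leq C_\varepsilon(1+r^{-\varepsilon})$.}

Suppose that $m_\rho(s)\leq Cs^\nu$ for all $s>0$ and some $\nu\in[0,1)$. This is true for $\nu=0$. To estimate $\Phi_\rho$ at distance $r$ from the axis, we split $\rho$ into its part in the cylinder of radius $r/2$ and its parts in the shells of inner radii $R_k:=2^{k-1}r$, $k\geq0$. For small $\alpha>0$, Lemma \ref{lemma:shell} $(i)$ yields
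\[
\Phi_\rho\leq\frac{2m_\rho(r/2)}r+C\sum_{k\geq0}R_k^{a\alpha-1+\nu(1-\gamma\alpha)}\leq Cr^{\nu-1}\big(1+r^{\alpha(a-\gamma\nu)}\big).
\]
Thus $\Phi_\rho$ is bounded on $\{r\geq1\}$, and $\Phi_\rho\leq C_\varepsilon r^{\nu-1-\varepsilon}$ on $\{r\leq1\}$ for any $\varepsilon>0$. At almost every point where $\rho>0$, \eqref{eq:EL} and $(L1)$ give
\[
\Phi_\rho\geq\kappa h_\rho(r)\geq\frac{\kappa c_0\,m_\rho(r)^2}{2r^2}.
\]
Hence $m_\rho(r)\leq Cr^{(1+\nu-\varepsilon)/2}$ at these points. This bound extends to all radii, because a positive value $m_\rho(s)$ is the essential supremum of $m_\rho(r)$ over $\{r<s,~\rho>0\}$. We can therefore replace $\nu$ by any number in $[0,(1+\nu)/2)$. After finitely many steps $\nu$ is as close to $1$ as we wish, and the Claim is proved.
\smallskip

Since $\rho\leq C\Phi_\rho^{1/(\gamma-1)}$, the $L^2$ norms of $\rho$ on unit balls are uniformly bounded. As $\rho\in L^1(\R^3)$, it follows that $\Phi_\rho$, and then $\rho$, is bounded. So $\Phi_\rho$ is of class $C^1$ and tends to zero at infinity. The function $h_\rho$ is continuous from $[0,\infty)$ to $(0,\infty]$, and thus \eqref{eq:EL} defines a continuous representative of $\rho$. If $\mu>0$, the support of $\rho$ is compact and $\|\rho\|_1=1$. \qed

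Next come the Pohozaev and Nehari identities.

\begin{lemma}\label{lemma:identities}
Let $\rho$ be a nonzero critical point of $E_\kappa$ or a solution of \eqref{P}. Then $\rho\in\mathcal P_\kappa$, and so $0<\beta_\kappa(\rho)<1/2$. If $(L2)$ holds, then
\begin{equation}\label{eq:mu}
\mu\|\rho\|_1\geq\theta\big(\beta_\kappa(\rho)\big)W(\rho),
\end{equation}
with equality when $L(m)=m^2$.
\end{lemma}
\proof Multiplying \eqref{eq:EL} by $\rho$ and integrating, we get
\begin{equation}\label{eq:Nehari}
\mu\|\rho\|_1=2W(\rho)-\gamma U(\rho)-\kappa\int_{\R^3}\rho\,h_\rho\,dx .
\end{equation}
In particular $T(\rho)\leq\int\rho h_\rho\,dx<\infty$ by \eqref{eq:T}, so that $\rho\in B$ in both cases. By \eqref{eq:EL}, the function $\rho^\gamma$ is of class $C^1$ in $\{r>0\}$, and there
\[
x\cdot\nabla\rho^\gamma=\rho\,x\cdot\nabla\Phi_\rho+\kappa\rho\,\frac{L(m_\rho(r))}{r^2}.
\]
Take $\chi\in C_c^\infty(\R^3)$ equal to $1$ near the origin, and let $Y(x):=\chi(x/R)x$. We multiply the last identity by $\chi(x/R)$ and integrate by parts over $\{r>\varepsilon\}$. The boundary term is $O(\varepsilon^2)$ since $\rho$ is bounded. Letting $\varepsilon\to0$, we obtain
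\[
-\int\rho^\gamma\,\mathrm{div}Y\,dx=-\frac12\iint\rho(x)\rho(y)\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^3}dxdy+\kappa\int\chi\Big(\frac xR\Big)\rho\,\frac{L(m_\rho(r))}{r^2}dx .
\]
The Lipschitz constant of $Y$ does not depend on $R$. So dominated convergence as $R\to\infty$ gives $-aU=-W+2\kappa T$, that is, $\rho\in\mathcal P_\kappa$.

With $\beta=\beta_\kappa(\rho)$ we now have $\kappa T=\beta W$ and $U=\alpha(\beta)W$. Under $(L2)$, \eqref{eq:T} shows that $\int\rho h_\rho\,dx\leq3T(\rho)$, with equality when $L(m)=m^2$. Hence \eqref{eq:mu} follows from \eqref{eq:Nehari}. \qed

\begin{lemma}\label{lemma:positive}
Let $\rho\neq0$ be a critical point of $E_\kappa$.
\begin{itemize}
\item[$(i)$] If $(L2)$ holds and $\beta_\kappa(\rho)>\beta_0$, then $\rho$ solves \eqref{P}.
\item[$(ii)$] For any $c>0$ there exists $\bar\kappa=\bar\kappa(c,\gamma,L)>0$ such that $\rho$ solves \eqref{P} whenever $\kappa<\bar\kappa$ and $W(\rho)\geq c/\kappa$.
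\end{itemize}
\end{lemma}
\proof By Lemma \ref{lemma:EL} it suffices to exclude $\mu=0$. In case $(i)$ this is done by \eqref{eq:mu}.

$(ii)$ Assume that $\mu=0$, $\kappa\leq1$ and $W:=W(\rho)\geq c/\kappa$. Then $\Phi_\rho\leq\gamma'\rho^{\gamma-1}+\kappa h_\rho$ everywhere. For any $R>0$ and $z_0\in\R$, the set $\{R<r<2R,~|z-z_0|<R\}$ contains a point $x$ with $\rho(x)\leq R^{-3}$. At this point,
\[
\frac1{4R}\int_{\{r<R,\,|z-z_0|<R\}}\rho\,dy\leq\Phi_\rho(x)\leq\gamma'R^{-a}+\frac{\kappa L(1)}{2R^2}.
\]
Choosing $R=\sqrt\kappa$, we find $Q_\rho(R)\leq C\kappa^{(1-a)/2}$. Since $\rho\in\mathcal P_\kappa$, we also have $U(\rho)\leq W/a$ and $\Theta(\rho)\leq CW/\kappa$. Now Lemma \ref{lemma:key} $(iii)$, with $\alpha=1/16$ and $\beta=(1-a\alpha)/2$, gives
\[
1\leq C\Big(\kappa^{\frac{1-a}8-\beta}W^{\alpha+\beta-1}+\kappa^{-\beta}W^{\alpha-1}+\kappa^{-\frac12}W^{-1}\Big).
\]
All the powers of $W$ are negative. Using $W\geq c/\kappa$, we arrive at
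\[
1\leq C'\Big(\kappa^{\frac{1-a}{16}}+\kappa^{1-\alpha-\beta}+\kappa^{\frac12}\Big)
\]
with $C'=C'(c,\gamma,L)$. This is impossible for small $\kappa$. \qed

\section{Ground states}\label{sect:groundstate}

Put $\alpha_*:=\alpha(\beta_*)=1-\beta_*$, and define $\kappa_0>0$ by
\[
\kappa_0^{\beta_*}:=\alpha_*^{\alpha_*}\beta_*^{\beta_*}K_{\beta_*}.
\]
For $\lambda_1,\lambda_2>0$, the weighted inequality of arithmetic and geometric means shows that on $B$
\begin{equation}\label{eq:AMGM}
\lambda_1U+\lambda_2T\geq\Big(\frac{\lambda_1U}{\alpha_*}\Big)^{\alpha_*}\Big(\frac{\lambda_2T}{\beta_*}\Big)^{\beta_*}\geq\lambda_1^{\alpha_*}\Big(\frac{\lambda_2}{\kappa_0}\Big)^{\beta_*}W .
\end{equation}
Let $\sigma$ be a maximizer for $K_{\beta_*}$ with $U(\sigma)=\alpha_*W(\sigma)$. Then $\kappa_0T(\sigma)=\beta_*W(\sigma)$, and thus
\begin{equation}\label{eq:sigma}
E_\kappa(\sigma)=(\kappa-\kappa_0)T(\sigma)\qquad\text{for all}~\kappa>0 .
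\end{equation}

\begin{lemma}\label{lemma:geometry}
For any $\kappa>0$ the following statements hold.
\begin{itemize}
\item[$(i)$] $E_\kappa\geq\frac12(U+\kappa T)-C_\kappa$ on $B$.
\item[$(ii)$] There exists $w_\kappa>0$ such that any $\rho\in B$ with $0<W(\rho)\leq w_\kappa$ satisfies $E_\kappa(\rho)\geq W(\rho)$ and $\rho\notin\mathcal P_\kappa$. One can take $w_\kappa=w_{\kappa_0}$ for $\kappa\geq\kappa_0$, and we do so.
\item[$(iii)$] $\inf_SE_\kappa=\inf_BE_\kappa\leq0$.
\end{itemize}
\end{lemma}
\proof By \eqref{eq:key}, $W\leq C\kappa^{-\beta}(U+\kappa T)^{\alpha+\beta}$. In view of \eqref{eq:betastar}, the choice $\beta\in(\beta_*,1/2)$ gives $(i)$. The choice $\beta\in(\beta_0,\beta_*)$ shows that $a(U+\kappa T)\geq2W$ when $W$ is small, and this gives $(ii)$.

For $(iii)$, fix $\varphi\in S$ supported in $\{r\geq1\}$. Given $\rho\in B$, let $\rho_s:=\rho+(1-\|\rho\|_1)\,s\star\varphi$. By \eqref{eq:T}, $T(\rho_s)\leq T(\rho)+\Lambda(1)e^{2s}/2$, so that $\rho_s\in S$. Also $W(\rho_s)\geq W(\rho)$, and $U(\rho_s)\to U(\rho)$ as $s\to-\infty$. Hence $\inf_SE_\kappa\leq E_\kappa(\rho)$. Finally $0\in B$. \qed

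Let $\mathcal O_\kappa:=\{\rho\in B~|~W(\rho)\geq w_\kappa\}$. By \eqref{eq:fiber}, the dilation invariant functional
\[
\Psi_\kappa(\rho):=\min\big\{E_\kappa(s\star\rho)~\big|~s\star\rho\in\mathcal O_\kappa\big\}
\]
is well defined on $B\setminus\{0\}$.

\begin{lemma}\label{lemma:level}
Let $0<\kappa<\hat\kappa:=\kappa_0+w_{\kappa_0}/T(\sigma)$. Then the level \eqref{eq:level} satisfies
\begin{equation}\label{eq:ekappa}
e_\kappa=\inf_{B\setminus\{0\}}\Psi_\kappa=\inf_{\mathcal O_\kappa}E_\kappa\leq(\kappa-\kappa_0)T(\sigma)
\end{equation}
and is attained. The minimizers of $E_\kappa$ on $\mathcal P_\kappa$ and on $\mathcal O_\kappa$ are the same. They satisfy $W>w_\kappa$ and are critical points of $E_\kappa$.
\end{lemma}
\proof By \eqref{eq:sigma} and Lemma \ref{lemma:geometry} $(ii)$, we have $W(\sigma)>w_\kappa$ for $\kappa\leq\kappa_0$, and so for all $\kappa$. Therefore
\[
\inf\Psi_\kappa=\inf_{\mathcal O_\kappa}E_\kappa\leq(\kappa-\kappa_0)T(\sigma)<w_\kappa .
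\]
Suppose that $\Psi_\kappa(\rho)<w_\kappa$. The minimum which defines $\Psi_\kappa(\rho)$ is not reached where $W(s\star\rho)=w_\kappa$, because $E_\kappa\geq w_\kappa$ there. So it is reached only where the derivative of \eqref{eq:fiber} vanishes, that is, on $\mathcal P_\kappa$. Since $\mathcal P_\kappa\subset\{W>w_\kappa\}$, this proves \eqref{eq:ekappa} and shows that the two problems have the same minimizers.

The set $\mathcal O_\kappa$ is stable under Steiner symmetrization, which does not increase $E_\kappa$. By Lemma \ref{lemma:geometry} $(i)$ and Lemma \ref{lemma:weak}, a subsequence of a symmetrized minimizing sequence converges weakly to a minimizer.

Let $\rho$ be any minimizer, let $\tilde\rho\in B$ and put $\rho_t:=(1-t)\rho+t\tilde\rho$. Then $\rho_t\in\mathcal O_\kappa$ for small $t>0$. As $U$, $T$ and $W$ are convex,
\[
0\leq E_\kappa(\rho_t)-E_\kappa(\rho)\leq t\Big[(U+\kappa T)(\tilde\rho)-(U+\kappa T)(\rho)-\int_{\R^3}\Phi_\rho(\tilde\rho-\rho)dx\Big],
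\]
which is \eqref{eq:critical}. \qed

\begin{lemma}\label{lemma:kappa1}
There exists $\kappa_1\in(0,\hat\kappa]$ such that, for $0<\kappa<\kappa_1$, every minimizer for $e_\kappa$ solves \eqref{P}. If $(L2)$ holds, one can take $\kappa_1>\kappa_0$.
\end{lemma}
\proof Choosing $e^s=W(\sigma)/(2\kappa T(\sigma))$ in \eqref{eq:fiber} and recalling that $a<1$, we find $c>0$ such that $E_\kappa(s\star\sigma)\leq-c/\kappa$ for all small $\kappa$. Then $s\star\sigma\in\mathcal O_\kappa$, and any minimizer $\rho$ satisfies $W(\rho)\geq-e_\kappa\geq c/\kappa$. The first claim follows from Lemma \ref{lemma:positive} $(ii)$.

Now assume $(L2)$. Any minimizer $\rho$ lies in $\mathcal P_\kappa$, so \eqref{eq:betastar} and \eqref{eq:ekappa} give
\[
\frac{2-a}a\big(\beta_*-\beta_\kappa(\rho)\big)W(\rho)=e_\kappa\leq(\kappa-\kappa_0)T(\sigma).
\]
If $\kappa\leq\kappa_0$, then $\beta_\kappa(\rho)\geq\beta_*>\beta_0$. If $\kappa>\kappa_0$, then $W(\rho)>w_{\kappa_0}$, and hence $\beta_\kappa(\rho)>\beta_0$ when $\kappa-\kappa_0$ is small. We conclude by Lemma \ref{lemma:positive} $(i)$. \qed

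\noindent\textbf{Proof of Theorem \ref{theorem:groundstate}.}
$(i)$ The infimum is finite by Lemma \ref{lemma:geometry} $(i)$. It is negative for $\kappa<\kappa_0$ by \eqref{eq:sigma} and Lemma \ref{lemma:geometry} $(iii)$. For $\kappa>\kappa_0$, \eqref{eq:AMGM} gives $E_\kappa>0$ on $S$, while the infimum is nonpositive.

$(ii)$ and $(iii)$ By Lemma \ref{lemma:identities}, all solutions of \eqref{P} belong to $\mathcal P_\kappa$. Hence Lemmas \ref{lemma:level} and \ref{lemma:kappa1} show that, for $\kappa<\kappa_1$,
\begin{equation}\label{eq:G}
\mathcal G_\kappa=\{\rho\in\mathcal O_\kappa~|~E_\kappa(\rho)=e_\kappa\}\neq\emptyset .
\end{equation}
If also $\kappa\leq\kappa_0$, then $e_\kappa\leq0$, whereas $E_\kappa>0$ on $S\setminus\mathcal O_\kappa$. So $\mathcal G_\kappa$ is the set of minimizers on $S$. Item $(iii)$ follows from Lemma \ref{lemma:kappa1} and Item $(i)$.

$(iv)$ If $\rho\in\mathcal P_\kappa$, then \eqref{eq:AMGM} with $\lambda_1=a$ and $\lambda_2=2\kappa$ gives $a^{\alpha_*}(2\kappa/\kappa_0)^{\beta_*}\leq1$. Since $\alpha_*/\beta_*=1/(1-a)$, this means $\kappa\leq\kappa_2$. \qed

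\section{Nonlinear stability}\label{sect:stability}

In this section $0<\kappa<\kappa_1$ is fixed. We need the compactness of minimizing sequences which are not symmetrized and whose angular momentum varies. To pass from $\rho_n^*$ to $\rho_n$ we use an idea of Burchard and Guo \cite{BG04}.

\begin{lemma}\label{lemma:compact}
Let $\Lambda_n$ be nondecreasing functions on $[0,1]$ such that, for some $c>0$ and all $m$,
\begin{equation}\label{eq:Lambdan}
\Lambda_n(m)\geq cm^3\qquad\text{and}\qquad\liminf_{n\to\infty}\Lambda_n(m)\geq\kappa\Lambda(m).
\end{equation}
Set $T_n(\rho):=\int_0^\infty\Lambda_n(m_\rho(s))s^{-3}ds$. Assume that $\rho_n\in X$, $W(\rho_n)\geq w_\kappa$ and
\[
\limsup_{n\to\infty}\,(U+T_n-W)(\rho_n)\leq e_\kappa .
\]
Then there exists $\bar\rho\in\mathcal G_\kappa$ such that, along a subsequence and after translations in $z$, $\rho_n\to\bar\rho$ in $L^1\cap L^\gamma(\R^3)$ and $W(\rho_n)\to W(\bar\rho)$.
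\end{lemma}
\proof We have $\Theta\leq2T_n/c$. So Lemma \ref{lemma:key} $(ii)$ with $\beta>\beta_*$ shows that $U$, $T_n$, $\Theta$ and $W$ are bounded along $\{\rho_n\}$. By \eqref{eq:Lambdan} and the continuity of $\Lambda$, one has $\liminf\Lambda_n(m_n)\geq\kappa\Lambda(m)$ whenever $\liminf m_n\geq m$. Fatou's lemma then gives
\begin{equation}\label{eq:lsc}
\kappa T(f)\leq\liminf_{n\to\infty}T_n(f_n)
\end{equation}
for any sequence $f_n\rightharpoonup f$ as in Lemma \ref{lemma:weak}.

Passing to a subsequence, we assume that $\rho_n^*\rightharpoonup\rho^\sharp$ in $L^\gamma(\R^3)$ and $W(\rho_n^*)-W(\rho_n)\to\omega\geq0$. By Lemma \ref{lemma:weak} and \eqref{eq:lsc}, $\rho^\sharp\in\mathcal O_\kappa$ and $E_\kappa(\rho^\sharp)\leq e_\kappa-\omega$. Hence $\omega=0$, and $\rho^\sharp\in\mathcal G_\kappa$ by \eqref{eq:G}. In particular $\rho^\sharp$ has mass one and its support has some finite diameter $R$. It follows that $\|\rho_n\|_1\to1$ and that the mass of $\rho_n^*$ outside this support tends to zero. Thus $N(\rho_n^*)\to0$, where
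\[
N(f):=\iint f(x)f(y)\Big(\frac1R-\frac1{|x-y|}\Big)_+dxdy .
\]
Write $\frac1t=(\frac1t-\frac1R)_++\frac1R-(\frac1R-\frac1t)_+$ and apply \eqref{eq:Riesz} to the first term. This gives
\[
N(\rho_n)\leq N(\rho_n^*)+2\big(W(\rho_n^*)-W(\rho_n)\big)\to0 .
\]
So there are points $y_n$ such that the mass of $\rho_n$ outside the ball of center $y_n$ and radius $2R$ tends to zero. By axisymmetry, $r(y_n)\leq2R$ for large $n$. After translations in $z$, the sequence $\{\rho_n\}$ is therefore tight.

Let $\bar\rho$ be the weak limit of a subsequence. Using Lemma \ref{lemma:weak} and \eqref{eq:lsc} again, we get $W(\rho_n)\to W(\bar\rho)$, $\bar\rho\in\mathcal G_\kappa$ and $U(\rho_n)\to U(\bar\rho)$. The convergence is then strong in $L^\gamma(\R^3)$ and, by tightness, in $L^1(\R^3)$. \qed

\noindent\textbf{Proof of Theorem \ref{theorem:stability}.}
If the theorem fails, there exist $b,\varepsilon>0$, admissible solutions $(\rho_n,v_n)$ satisfying \eqref{eq:b}, and times $t_n$ such that
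\[
d(\rho_n(0),v_n(0))\to0\qquad\text{and}\qquad d(\rho_n(t_n),v_n(t_n))\geq\varepsilon .
\]
We pass to subsequences and translate in $z$ without further notice. By $(A3)$, the mass $M_n$ of $\rho_n(t)$ is constant, and $M_n\to1$. Let $\hat\rho_n:=\rho_n/M_n$. The law $\nu_n$ of $j_n(t)$ under the probability $\hat\rho_n(t)dx$ is also independent of $t$. Let $L_n$ be the nondecreasing quantile function of $j_n^2$, let $\Lambda_n(m):=\int_0^mL_n(\tau)d\tau$, and define $T_n$ as in Lemma \ref{lemma:compact}.

\smallskip
\textbf{Claim 1.} \emph{$U$, $\Theta$, $W$ and the kinetic energy are bounded uniformly in $n$ and $t$.}

The integral of $j_n^2$ over a set of probability $m$ is at least $\Lambda_n(m)$. Hence, at each time,
\begin{equation}\label{eq:bathtub}
\frac12\int_{\R^3}\hat\rho_n|v_n|^2dx\geq\frac12\int_{\R^3}\hat\rho_n\frac{j_n^2}{r^2}dx=\int_0^\infty\Big(\int_{\{r<s\}}\hat\rho_nj_n^2\,dx\Big)\frac{ds}{s^3}\geq T_n(\hat\rho_n).
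\end{equation}
By \eqref{eq:b}, $L_n(m)\geq(bM_nm)^2$. So the first part of \eqref{eq:Lambdan} holds, and the kinetic energy controls $\Theta(\hat\rho_n)$. The initial energies are bounded from above. Claim 1 now follows from $(A2)$ and Lemma \ref{lemma:key} $(ii)$ with $\beta>\beta_*$. The same argument proves Remark \ref{remark:stability} $(ii)$.

\smallskip
\textbf{Claim 2.} \emph{$H(\rho_n(0),v_n(0))\to e_\kappa$, and $\nu_n$ converges weakly to the law $\nu$ of $\sqrt{\kappa L}$ under Lebesgue measure on $[0,1]$.}

By Lemma \ref{lemma:compact}, with all the functions $\Lambda_n$ equal to $\kappa\Lambda$, any sequence in $\mathcal G_\kappa$ has a translated subsequence converging in $L^1\cap L^\gamma(\R^3)$ to a ground state. Along it $U$ and $W$, and thus $T$, converge. The fields $\sqrt\rho\,v_\rho$ converge in $L^2(\R^3)$ as well, since they converge a.e. along a subsequence and their norms converge. Hence there exists $\bar\rho_0\in\mathcal G_\kappa$ such that
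\[
\rho_n(0)\to\bar\rho_0\quad\text{in}~L^1\cap L^\gamma(\R^3),\qquad\sqrt{\rho_n(0)}\,v_n(0)\to\sqrt{\bar\rho_0}\,v_{\bar\rho_0}\quad\text{in}~L^2(\R^3),
\]
and a.e. By Claim 1 and Lemma \ref{lemma:weak}, $W(\rho_n(0))\to W(\bar\rho_0)$, and so the energies tend to $e_\kappa$. Also $j_n(0)\to\sqrt{\kappa L(m_{\bar\rho_0}(r))}$ a.e. on $\{\bar\rho_0>0\}$. Since $m_{\bar\rho_0}(r)$ is uniformly distributed under $\bar\rho_0\,dx$, Claim 2 is proved.

\smallskip
\textbf{Claim 3.} \emph{There exists $\bar\rho\in\mathcal G_\kappa$ such that $\rho_n(t_n)\to\bar\rho$ in $L^1\cap L^\gamma(\R^3)$ and}
\begin{equation}\label{eq:kinetic}
\limsup_{n\to\infty}\frac12\int_{\R^3}\rho_n(t_n)|v_n(t_n)|^2dx\leq\kappa T(\bar\rho)=\frac12\int_{\R^3}\bar\rho\,|v_{\bar\rho}|^2dx .
\end{equation}

By Claim 2, $L_n\to\kappa L$ on $(0,1)$, and Fatou's lemma gives the second part of \eqref{eq:Lambdan}. From $(A2)$, \eqref{eq:bathtub} and Claims 1 and 2,
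\[
\sup_t\,(U+T_n-W)(\hat\rho_n(t))\leq e_\kappa+o_n(1).
\]
The function $t\mapsto W(\hat\rho_n(t))$ is continuous by $(A1)$, Claim 1 and Lemma \ref{lemma:weak}. For large $n$ it exceeds $w_\kappa$ at $t=0$. If it took the value $w_\kappa$ for infinitely many $n$, Lemma \ref{lemma:compact} would give a ground state with $W=w_\kappa$, against Lemma \ref{lemma:level}. So Lemma \ref{lemma:compact} applies to $\hat\rho_n(t_n)$ and provides $\bar\rho$. Since $U$ and $W$ converge, \eqref{eq:kinetic} follows from $(A2)$.

\smallskip
\textbf{Claim 4.} \emph{$\sqrt{\rho_n(t_n)}\,v_n(t_n)\to\sqrt{\bar\rho}\,v_{\bar\rho}$ in $L^2(\R^3)$.}

All functions are now evaluated at time $t_n$. Let $\bar\jmath(x):=\sqrt{\kappa L(m_{\bar\rho}(r))}$, and let $\pi_n$ be the law of $(x,j_n(x))$ under $\hat\rho_n\,dx$. Then $\pi_n$ converges weakly to a probability $\pi$ on $\R^3\times\R$ with marginals $\bar\rho\,dx$ and $\nu$. As in \eqref{eq:bathtub},
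\[
\int_{\{r<s\}}j^2d\pi\geq\kappa\Lambda(m_{\bar\rho}(s))=\int_{\{r<s\}}\bar\jmath^{\,2}d\pi\qquad\text{for all}~s>0 .
\]
On the other hand, $\frac12\int j^2r^{-2}d\pi\leq\kappa T(\bar\rho)$ by \eqref{eq:kinetic} and lower semicontinuity. Integrating the last display against $s^{-3}ds$, we see that it is an equality for a.e. $s$, and by continuity for all $s$. This says that $\bar\jmath^{\,2}$ is the conditional expectation of $j^2$ given $r$. Both $j$ and $\bar\jmath$ have the law $\nu$, whose support is a compact subset of $[0,\infty)$. Therefore
\[
\int(j^2-\bar\jmath^{\,2})^2d\pi=\int j^4d\pi-\int\bar\jmath^{\,4}d\pi=0,
\]
and $j=\bar\jmath$ holds $\pi$-a.e. Since $\bar\jmath$ is continuous, $\int\hat\rho_n\min\{1,|j_n-\bar\jmath|\}dx\to0$. We may thus assume that $\sqrt{\rho_n}\,j_n/r\to\sqrt{\bar\rho}\,\bar\jmath/r$ a.e. on $\{\bar\rho>0\}$. The sequence is bounded in $L^2$, so it also converges weakly on this set. Hence
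\[
\int_{\R^3}\sqrt{\rho_n}\,v_n\cdot\sqrt{\bar\rho}\,v_{\bar\rho}\,dx=\int_{\R^3}\sqrt{\rho_n}\,\frac{j_n}{r}\,\sqrt{\bar\rho}\,\frac{\bar\jmath}{r}\,dx\to\int_{\R^3}\bar\rho\,|v_{\bar\rho}|^2dx,
\]
and Claim 4 follows from \eqref{eq:kinetic}.

\smallskip
Claims 3 and 4 give $d(\rho_n(t_n),v_n(t_n))\to0$, a contradiction. \qed

\section{Further solutions}\label{sect:further}

In this section $L$ satisfies $(L0)-(L2)$.

\subsection{Proof of Theorem \ref{theorem:ratio}}

Fix $\beta\in(\beta_0,1/2)$. By Lemma \ref{lemma:extremal} there is a maximizer $\rho$ for $K_\beta$ with $U(\rho)=\alpha W(\rho)$. We set $\kappa:=\beta W(\rho)/T(\rho)$, so that $\beta_\kappa(\rho)=\beta$. For $\tilde\rho\in B$, we apply the inequality $W\leq K_\beta U^\alpha T^\beta$ to $(1-t)\rho+t\tilde\rho$. By convexity,
\[
W(\rho)+t\int_{\R^3}\Phi_\rho(\tilde\rho-\rho)dx\leq K_\beta\big[(1-t)U(\rho)+tU(\tilde\rho)\big]^\alpha\big[(1-t)T(\rho)+tT(\tilde\rho)\big]^\beta .
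\]
Equality holds at $t=0$, and comparing the derivatives there gives exactly \eqref{eq:critical}. By Lemma \ref{lemma:positive} $(i)$, $\rho$ solves \eqref{P}.

Conversely, let $\rho$ solve \eqref{P}. Lemma \ref{lemma:identities} gives $0<\beta_\kappa(\rho)<1/2$, which settles the case $\gamma\geq6/5$. On the plane $\{z=0\}$ we have $\Phi_\rho-\kappa h_\rho\sim1/r$ as $r\to\infty$. Since $\rho$ has compact support, this forces $\mu>0$. When $L(m)=m^2$, equality in \eqref{eq:mu} then gives $\theta(\beta_\kappa(\rho))>0$, that is, $\beta_\kappa(\rho)>\beta_0$. \qed

\subsection{Proof of Theorem \ref{theorem:second}}

We use a special case of Szulkin's mountain pass theorem. The compactness assumed below implies his Palais--Smale condition.

\begin{lemma}[{\cite[Theorem 3.2]{Sz86}}]\label{lemma:Szulkin}
Let $Z$ be a Banach space and $I=I_1+I_2$, where $I_1\in C^1(Z,\R)$ and $I_2:Z\to(-\infty,+\infty]$ is convex and lower semicontinuous. Assume that the sublevel sets of $I$ are compact, that $I(0)=0$, that $I\geq c>0$ on a sphere $\{\|u\|=R\}$, and that $I(e)\leq0$ for some $e$ with $\|e\|>R$. Then there exists $u\in Z$ such that $c\leq I(u)<\infty$ and
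\[
I_2(\tilde u)-I_2(u)+I_1'(u)[\tilde u-u]\geq0\qquad\text{for all}~\tilde u\in Z .
\]
\end{lemma}

Take $Z=\dot H^{-1}(\R^3)$ with the norm $W^{1/2}$, and $I_1=-W$. Let $I_2=U+\kappa T$ on the convex set $B^*:=\{\rho\in B~|~\rho=\rho^*\}$, and $I_2=+\infty$ elsewhere. By Lemma \ref{lemma:weak}, the sublevel sets of $I_2$ are compact. So $I_2$ is lower semicontinuous and, by Lemma \ref{lemma:geometry} $(i)$, the sublevel sets of $I$ are compact. By Lemma \ref{lemma:geometry} $(ii)$, $I\geq w_\kappa$ on the sphere $\{W=w_\kappa\}$. Since $\kappa\leq\kappa_0$, we have $I(\sigma^*)\leq0$ by \eqref{eq:sigma}, and $W(\sigma^*)>w_\kappa$.

Lemma \ref{lemma:Szulkin} gives $\rho\in B^*$ with $E_\kappa(\rho)\geq w_\kappa>0$ such that \eqref{eq:critical} holds for all $\tilde\rho\in B^*$. For a general $\tilde\rho\in B$, replacing $\tilde\rho$ by $\tilde\rho^*$ does not change the left side of \eqref{eq:critical} and, by \eqref{eq:Riesz}, does not decrease the right side. So $\rho$ is a nonzero critical point of $E_\kappa$. As $\beta_0=0$ when $\gamma\geq6/5$, Lemma \ref{lemma:positive} $(i)$ shows that $\rho$ solves \eqref{P}. \qed

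\section{Final remarks}\label{sect:final}

We end with a comment on $(L1)$ and two questions that we leave open.

\begin{remark}
Some lower bound on $L$ near zero is necessary for Theorem \ref{theorem:groundstate} $(i)$. Suppose that $L=0$ on $[0,m_0]$ with $0<m_0<1$. Take bounded axisymmetric densities $\rho_1$, of mass $m_0$ and supported in the unit ball, and $\rho_2$, of mass $1-m_0$ and supported in $\{r>1\}$. Then $T(s\star\rho_1+\rho_2)$ does not depend on $s\geq0$, and
\[
E_\kappa(s\star\rho_1+\rho_2)\leq C+e^{as}U(\rho_1)-e^sW(\rho_1)\to-\infty\qquad\text{as}~s\to+\infty .
\]
\end{remark}

\begin{remark}
Under $(L2)$, the set of $\kappa>0$ for which \eqref{P} is solvable contains $(0,\kappa_1)$ and is contained in $(0,\kappa_2]$. When $\gamma\geq6/5$ one has $\kappa_0<\kappa_1\leq\kappa_2<1.8\,\kappa_0$, so the undecided range is short. We do not know whether this set is an interval.
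\end{remark}

\begin{remark}
Since the solution of Theorem \ref{theorem:second} comes from a mountain pass, we expect it to be unstable for every $\kappa\leq\kappa_0$. We have not proved this. By Remark \ref{remark:stability} $(ii)$, within the class \eqref{eq:b} such an instability could not end in the collapse of a positive amount of mass.
\end{remark}

\end{document}
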